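# The Scanning Complexity of Sorting, and Knuth's Problem on Stacks in Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nebel, Wild and Martínez explained the speed of dual-pivot Quicksort by counting *scanned elements*, the total distance travelled by the array indices. We determine the complexity of sorting itself in this measure. With h indices, (1+o(1)) n log_h n scanned elements are necessary and sufficient, under a restriction on index resets that the standard Quicksort variants satisfy.

The lower bound comes from a general counting theorem for compositions of nearly monotone maps. The same theorem answers Knuth's question on the number of stacks in series needed to sort n items: it is (1−o(1)) log₂ n. The best previous lower bound was 0.561 log₂ n.

## 1. Introduction

Throughout, lg = log₂ and γ(n) = (log n)^{2/3} log log n.

### 1.1 Scanned elements

Nebel, Wild and Martínez [9] showed that comparisons, swaps and instruction counts do not explain why Yaroslavskiy's dual-pivot Quicksort beats classic Quicksort. The number of scanned elements does; see also [14]. They optimized this cost over all pivot choices. Aumüller, Dietzfelbinger and Klaue [2] did the same for a family of multi-pivot partitioning methods.

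These results concern particular algorithms. They do not say whether a third index gives an inherent advantage, or how much could be gained from it. I know of no earlier lower bound for general algorithms with a sharp constant. (Wang [13] studies head movement when the keys cannot be moved, which is a different problem.)

**The model.** There is an array with cells indexed by ℤ, together with r registers and h indices. Each cell or register holds at most one item. Initially n distinct items lie in cells 1,…,n, and at the end they must lie there in sorted order.

A location is *open* if it is a register or a cell with an index on it. Items in open locations may be compared, swapped and copied for free, and all bookkeeping is free. An index moves in one of two ways:

- A *step* moves it to an adjacent cell and costs one scanned element.
- A *reset* moves it to any cell. As in [9], this is free.

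Resets must be restricted, since otherwise every step could be called a reset. An algorithm has *sparse resets* if there is a constant c₀ such that, on a uniformly random input and for every s ≥ 1, the expected number of resets over a distance of at least s is at most c₀n/s.

The Quicksort variants of [2, 9] have sparse resets. Each call makes O(1) resets within its parent's subarray, and on average O(n/s) calls have size at least s. The condition excludes algorithms that rely on random access, such as Heapsort.

**Theorem 1.** *Fix h ≥ 2. On a uniformly random input, every sorting algorithm with h indices, r registers and sparse resets makes in expectation at least*

$$n\log_h n-O\big(n\gamma(n)+n\log(r+2)\big)$$

*steps. This holds even if the algorithm is told the input permutation in advance.*

**Theorem 2.** *For every fixed h ≥ 2 there is a randomized in-place Quicksort with h indices, h−1 registers and sparse resets that makes at most n log_h n + O(n) steps in expectation on every input. It makes at most ⌈lg h⌉ n log_h n + O(n) comparisons in expectation. If h is a power of two, this is the optimal n lg n + O(n).*

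Thus, for h−1 ≤ r ≤ n^{o(1)}, the optimal coefficient of n ln n is exactly 1/ln h. The table compares it with the values from [9].

| Indices | Algorithm | Coefficient of n ln n |
|---|---|---|
| 2 | Classic Quicksort, no sampling | 2 |
| 2 | **Optimum** | **1/ln 2 ≈ 1.4427** |
| 3 | Yaroslavskiy, tertiles of five (the Java 7 choice) | 1.4035 |
| 3 | Yaroslavskiy, best possible pivots | 1.1346 |
| 3 | **Optimum** | **1/ln 3 ≈ 0.9102** |

So no two-index algorithm in this model can match Yaroslavskiy's algorithm with tertiles of five. Classic Quicksort approaches the two-index optimum as its sample grows. Yaroslavskiy's method stays about 25% above the three-index optimum, however its pivots are chosen.

### 1.2 Stacks in series

In a system of T *stacks in series*, items move from the input to stack 1, from the top of each stack to the next stack, and from stack T to the output. Let St(n) be the least T that suffices to sort every permutation of length n.

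Knuth [5, Exercises 5.2.4–19, 20] and Tarjan [11] showed that

½ lg n − O(1) ≤ St(n) ≤ ⌈lg n⌉,

and Knuth asked for the true rate of growth. Jiang, Li and Vitányi [4] proved the same lower bound for the average case. Schaeffer [10] raised the constant ½ to 0.561 with computer assistance, which is the best bound I know of. The question appears as Problem 5.3 in Vatter's 2026 list [12].

**Theorem 3.** *For T ≤ lg n, at most 2^{Tn+O(nγ(n))} permutations of length n can be sorted by T stacks in series. Consequently*

$$\lg n-O(\gamma(n))\le \mathrm{St}(n)\le\lceil\lg n\rceil ,$$

*and all but a 2^{−n} fraction of the permutations need lg n − O(γ(n)) stacks.*

### 1.3 The idea

A pass that reads d streams and writes d streams has d² choices per item. Direct counting therefore loses a factor of two.

Instead, plot the composition of j such passes as a set of points in the plane. The points lie on monotone curves, and every horizontal or vertical line meets at most d^j curves. The number of grid boxes met by a monotone curve is about its width *plus* its height. So on a coarse grid an item has on average about 2d^j possible destinations, rather than d^{2j}. The list of boxes is cheap to describe, and for large j the factor 2 is negligible.

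Real executions are not made of clean passes. We show that they are nearly monotone at some scale, and that local disturbances do no harm even when later passes magnify them.

Tracking items only up to blocks goes back to Floyd [3] and Aggarwal and Vitter [1]. Counting occupied boxes is familiar from Marcus and Tardos [6].

## 2. A counting theorem

Fix an integer d ≥ 2 and a constant c ≥ 1. Implied constants may depend on both. Let n be large, and put

$$k=\lceil(\lg n)^{1/3}\rceil,\qquad K=(2d)^k .$$

Then lg n ≤ k³ and k² lg k = Θ(γ(n)).

A *diagram on N slots* consists of n vertex-disjoint directed paths whose vertices, called *slots*, lie in {1,…,N}. An arc (u,v) has *source* u and *target* v. The *permutation of the diagram* maps i to j if the path with the i-th smallest first slot has the j-th smallest last slot.

Let ρ ≥ 1 be an integer and put B = Kρ. The *window* of a slot u is ⌈u/B⌉. The *box* of a pair (u,v) is (⌈u/B⌉, ⌈v/B⌉).

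A *ρ-strand* is a set of arcs satisfying one of the following:

- for all its arcs (u,v), (u′,v′) with u′ > u+ρ, we have v′ > v;
- for all its arcs (u,v), (u′,v′) with u′ > u+ρ, we have v′ < v.

The *span* of a set of slots is the smallest real interval containing it. A set of arcs thus has a source span and a target span. A family of sets of arcs has *overlap at most d* if every real number lies in at most d source spans and at most d target spans.

A diagram is *ρ-regular* if its arcs can be divided into three kinds:

- **(R1)** *Strand arcs.* These are partitioned into at most cN/B ρ-strands, with overlap at most d.
- **(R2)** *Stray arcs.* There are at most cN/k of them, and they occupy at most cN/B boxes.
- **(R3)** *Wild arcs.* There are at most cN/K of them.

**Theorem 4.** *Let n ≤ N ≤ n lg² n and B = Kρ ≤ N. The number of permutations of ρ-regular diagrams on N slots is at most*

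$$2^{\,N\lg d+O(n\lg B+(N\lg k)/k)} .$$

A *j-chain* is a subpath z₀ → z₁ → … → z_j consisting of strand arcs. Its box is the box of (z₀, z_j).

**Lemma 5.** *In a ρ-regular diagram, for each 1 ≤ j ≤ k there is a set D_j of at most (ck+2)d^j N/B boxes that contains the boxes of all but O(k²N/2^k) of the j-chains.*

*Proof.* Two distinct j-chains z, z′ *clash* if |z_i − z′_i| ≤ ρ for some 0 ≤ i < j. Since the paths are disjoint, a j-chain is determined by i and z_i. Hence each chain clashes with at most 2ρk others.

Let I be a maximal set of j-chains, no two of which clash or have the same box. Let D_j be the set of their boxes. By maximality, every chain whose box is not in D_j clashes with a member of I. So there are at most 2ρk|I| such chains. Since ρd^k/B = 2^{−k}, it suffices to prove

$$|I|\le (ck+2)\,d^jN/B. \tag{1}$$

For a chain, write σ_i for the strand containing (z_{i−1}, z_i). Members of I do not clash, which gives the following property.

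> (∗) Among the chains of I with a given σ_i, the order of the slots z_i is either the same as the order of the slots z_{i−1}, or its reverse.

For 1 ≤ i ≤ j, an *i-class* is a nonempty set consisting of all chains of I with given σ₁,…,σ_i. A half-integer θ *cuts* a class *at level l* if the class contains a chain with z_l < θ and a chain with z_l > θ.

**Claim A.** *Each θ cuts at most d^i of the i-classes at level 0, and at most d^i of them at level i.*

Suppose θ cuts a class at level 0. Then θ lies in the source span of σ₁, which leaves at most d choices for σ₁. Fix σ₁. By (∗), some half-integer θ₁ divides the chains of I with this σ₁ at level 1 into the same two groups as θ does at level 0. We choose θ₁ depending only on θ and σ₁.

Now θ₁ cuts the class at level 1. So it lies in the source span of σ₂, which leaves at most d choices for σ₂. Continuing gives at most d^i classes. For level i, argue backwards using target spans.

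**Claim B.** *If there are M strands, the number ν_i of i-classes is at most iMd^{i−1}.*

Clearly ν₁ ≤ M. An (i+1)-class is determined by an i-class X and a strand σ such that the span of the slots z_i of X meets the source span of σ. Let x and u be the left ends of these two spans.

If x ≥ u, then x lies in the source span of σ. For a given X, this allows at most d strands. If x < u, then u − ½ cuts X at level i. For a given σ, this allows at most d^i classes, by Claim A. Hence ν_{i+1} ≤ dν_i + Md^i, and Claim B follows by induction.

Finally, list the chains of a j-class by increasing z₀. By (∗), z_j is monotone along the list. Consecutive chains have different boxes, so a boundary between two windows separates them at level 0 or at level j. A given boundary does so at most once per level. The size of the class is therefore at most 1 plus the number of boundaries that cut it at level 0, plus the number that cut it at level j.

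There are at most N/B boundaries. Summing over the classes and using both claims,

$$|I|\le jMd^{j-1}+2d^jN/B .$$

Since M ≤ cN/B, this proves (1). ∎

*Proof of Theorem 4.* Take a ρ-regular diagram. Let D₁,…,D_k be given by Lemma 5, and let D₀ be the set of boxes of the stray arcs.

**Hops.** We cut the paths into *hops*. Each stray or wild arc is a hop by itself. Each maximal run of strand arcs is cut into k-chains and at most one shorter chain, and these chains are hops. There are O(N/k) stray and wild arcs, so the number of hops is S = O(n + N/k).

Call a hop *expensive* if it is a wild arc, or a j-chain whose box is not in D_j. By (R3) and Lemma 5, there are O(k³N/2^k) expensive hops.

**A Markov chain on the windows.** Let w = ⌈N/B⌉ be the number of windows. Define

$$A(a,b)=\frac1w+\sum_{j=0}^k d^{-j}\,\mathbf 1[(a,b)\in D_j],\qquad W(a)=\sum_bA(a,b),\qquad P(a,b)=\frac{A(a,b)}{W(a)} .$$

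The matrix P is stochastic. By the bounds on |D_j|, we have Σ_a W(a) = O(k²N/B).

In sums over hops, (a,b) denotes the box formed by the first and last slot of the hop. At most B hops start in any one window. Using lg x ≤ 3 lg k + x/k³, we get

$$\sum_{\text{hops}}\lg W(a)\le 3S\lg k+\frac{B}{k^3}\sum_aW(a)=3S\lg k+O(N/k).$$

The quantity −lg A(a,b) is at most 0 for a stray arc. It is at most j lg d for a j-chain that is not expensive. It is at most lg w = O(k³) for every hop. There are at most N arcs, and k⁶/2^k = O(1/k). Hence

$$-\sum_{\text{hops}}\lg P(a,b)\le N\lg d+O\big((n+N/k)\lg k\big).$$

Let Q = Σ_{m≥0} 2^{−m−1}P^m, which is again stochastic. Order the paths by their first slots. Let a_i and b_i be the windows of the first and last slot of the i-th path.

If this path has m hops, then Q(a_i,b_i) is at least 2^{−m−1} times the product of P over its hops. Multiplying over all paths gives

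$$\prod_{i=1}^nQ(a_i,b_i)\ge2^{-\Lambda},\qquad \Lambda=N\lg d+O\big((n+N/k)\lg k\big), \tag{2}$$

where Λ can be taken to be the same for all the diagrams.

**Counting.** We specify the permutation in four stages.

1. Choose the set of first slots. There are at most (eN/n)^n = 2^{O(n lg k)} ways. This fixes a₁,…,a_n.
2. Choose D₀,…,D_k. Each consists of O(kN/2^k) boxes out of at most N². So there are 2^{O(k⁵N/2^k)} = 2^{O(N/k)} ways. This fixes Q.
3. Choose (b₁,…,b_n). The products in (2) sum to 1 over all such vectors, so at most 2^Λ vectors satisfy (2).
4. Choose the last slot of each path inside its window. There are at most B^n ways.

Since lg k ≤ lg B, multiplying these four bounds proves the theorem. ∎

## 3. Stacks in series: proof of Theorem 3

Take d = 2, so that K = 4^k. Put N = (T+1)n, and consider an execution that sorts a permutation.

Give the i-th input item slot i. Give the i-th item to leave stack τ slot τn+i. Joining the successive slots of each item yields a diagram whose permutation is the input permutation. The arcs of stack τ have their sources in ((τ−1)n, τn] and their targets in (τn, (τ+1)n]. So overlap can be checked one stack at a time.

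Number the 2n pushes and pops of each stack separately. The *duration* of an arc is the number of its pop minus the number of its push.

The intervals (K^i, K^{i+1}] for 0 ≤ i < k are disjoint. So one of them contains the durations of at most N/k arcs. Write this interval as (ρ, B]. Then B = Kρ ≤ 4^{k²} ≤ n. Call an arc *short* if its duration is at most ρ, *long* if its duration exceeds B, and *stray* otherwise. There will be no wild arcs.

Fix a stack, and cut its operations into m = ⌈2n/B⌉ consecutive *phases* of at most B operations each. An arc has *type* (p,q) if it is pushed in phase p and popped in phase q.

The last-in first-out rule forbids two types (p,q) and (p′,q′) with p < p′ < q < q′. Hence the types with p < q are the edges of an outerplanar graph on m vertices. There are at most 2m of them, and so at most 3m types in all.

**Stray arcs.** The sources of the arcs pushed in one phase lie among B consecutive slots. The same holds for the targets of the arcs popped in one phase. So each type occupies at most four boxes. All arcs of all stacks together occupy at most 12mT = O(N/B) boxes. This gives (R2).

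**Short arcs.** Suppose an item x with a short arc is pushed before an item y and popped after y. Then y is pushed while x is on the stack, so their sources differ by at most ρ. Hence all short arcs of the stack form a single ρ-strand.

**Long arcs.** Group the long arcs of the stack by type. All these types have p < q.

The items pushed in phase p and popped in later phases are all on the stack at the end of phase p. They therefore leave in the reverse of their order of arrival. It follows that each group is a decreasing strand. It also follows that, for fixed p, the phase q is a non-increasing function of the source. So groups with the same p have disjoint source spans. Groups with different p plainly have disjoint source spans as well.

Applying the same argument to the items on the stack at the start of phase q shows that the target spans of the groups are disjoint.

Together with the short strand, we have at most 2m+1 strands for each stack, with overlap at most 2. This gives (R1).

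The diagram is therefore ρ-regular, with an absolute constant c, for one of k possible values of ρ. We have lg B ≤ 2k² and N = O(nk³). By Theorem 4, the number of sortable permutations is at most

$$k\cdot2^{(T+1)n+O(nk^2\lg k)}=2^{Tn+O(n\gamma(n))}.$$

Now n! ≥ 2^{n lg n − 2n}. So for a large enough constant C and T ≤ lg n − Cγ(n), this number is at most 2^{−n}n!. The upper bound St(n) ≤ ⌈lg n⌉ is the classical one [5]. ∎

## 4. The scanning lower bound

Take d = h, so that K = (2h)^k. Put R = r+h and L₀ = RK^{3k}. Then lg L₀ = lg R + O(k²).

**Proposition 6.** *Let N₀ ≤ n lg n. The number of permutations that can be sorted with at most N₀ steps and at most n/L₀ resets is at most*

$$2^{N_0\lg h+O(n\lg R+n\gamma(n))}.$$

If L₀ > n, this follows from n! ≤ L₀^n. So assume L₀ ≤ n, and fix such an execution.

### 4.1 The diagram of an execution

We add a prelude and a postlude, in which no item changes its location.

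- In the prelude, all indices start at 0. Index 1 steps to n+1. Then h resets put the indices in their true starting positions.
- In the postlude, h resets put all indices at −n. Then index 1 steps to n.

Call steps and resets *moves*, and number them 1, 2, … in order. There are at most N = N₀ + 5n moves, of which J = O(n/L₀) are resets.

To deal with copying, trace the final copy of each item back to the input and ignore all other copies. At each move, every item then has one location, and different items have different locations. Call an item open if its location is open. At most R items are open at any time, and an item that is not open stays in its cell.

A *rest* of an item is a pair of moves (u,v) such that the item is open just before move u and just after move v, but not in between. Its *duration* is v−u. Each move begins at most one rest and opens at most one item. In particular, there are at most N rests.

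By the pigeonhole principle, there is a value λ = RK^{3i} with 0 ≤ i < k such that at most N/k rests have their duration in (λ, λK³]. Put

$$\rho=\lambda K,\qquad B=\lambda K^2,\qquad L=\lambda K^3\le L_0 .$$

A rest is *short* if its duration is at most λ, *long* if its duration exceeds L, and *medium* otherwise.

The slots of our diagram are the moves. The path of an item starts at the prelude move that first opens it. It continues through the ends of the item's medium and long rests, in order of time. These paths are vertex-disjoint.

The last rest of an item ends when the postlude reaches its final cell. This rest has duration greater than n, so it is long. Hence the permutation of the diagram is the input permutation.

Each arc (z,v) belongs to one medium or long rest (u,v), and z < u. Call u−z the *delay* of the arc. Between moves z and u, the item is always open or in a short rest. So the delays of all arcs sum to at most RN + λN ≤ 2λN. Consequently,

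$$\text{at most }2N/K\text{ arcs have delay greater than }\rho. \tag{3}$$

### 4.2 The structure of the rests

Let s ≤ L₀ be a positive integer. Cut the sequence of moves after every multiple of s, and also before and after every reset. Call the resulting pieces *s-epochs*. Each consists of a single reset or only of steps. Their number is m ≤ N/s + 2J + 1 = O(N/s).

A cell is *abandoned* in an epoch if it carries an index at some time in the epoch, but not at its end. Its *departure* is the last move of the epoch that leaves it.

Symmetrically, a cell is *discovered* in an epoch if it carries an index at some time in the epoch, but not at its start. Its *arrival* is the first move of the epoch that enters it.

A *bundle* is an interval of cells together with two epochs E < E′ such that:

- every cell of the interval is abandoned in E, and is next discovered in E′;
- the departures in E are monotone along the interval, and so are the arrivals in E′.

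A rest *belongs* to the bundle if it is the pair (departure, arrival) of one of its cells.

**Lemma 7.** *There is a family of at most 6hm bundles such that every rest that begins and ends in different epochs belongs to one of them. Bundles in the family with the same first epoch have disjoint intervals, and so do bundles with the same second epoch.*

*Proof.* We first show that the cells abandoned in an epoch E split into at most 2h intervals, along each of which the departures are monotone. This is trivial if E is a reset. Otherwise, let F be the set of index positions at the end of E.

Suppose the departure from a cell x is a step to the right. No index is on x again during E. So the departing index ends at or beyond the nearest point q of F to the right of x. On the way it visits every cell y with x < y < q. Each such y is therefore abandoned, with a later departure than x.

The departure from y is also to the right. Otherwise the departing index, which can touch neither x nor y again, would end strictly between them, where F has no point.

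So the cells with rightward departures form at most h intervals, each ending just left of a point of F, and the departures increase along each. Leftward departures are symmetric. Call these at most 2h intervals the *exit intervals* of E. Reversing time, the cells discovered in an epoch split into at most 2h *entry intervals* with monotone arrivals.

Now process the epochs in order. We maintain a partition of the cells that have been abandoned and not yet rediscovered into intervals called *pieces*. Each piece is part of one exit interval. To process an epoch E′:

1. Cut the pieces at the ends of the entry intervals of E′. This increases the number of pieces by at most 4h.
2. Remove each piece that lies inside an entry interval, and declare it a bundle.
3. Add the at most 2h exit intervals of E′ as new pieces.

The pieces remain disjoint, because step 2 removes every cell of an old piece that is visited in E′. Each bundle uses up one piece, so there are at most 6hm bundles.

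A rest that joins two different epochs begins with the departure from its cell and ends with the next arrival there. So it belongs to a bundle. For a given epoch, each cell is added at most once and removed at most once, which gives the disjointness statements. ∎

### 4.3 The diagram is regular

**Stray arcs.** Declare an arc stray if its rest is medium and its delay is at most ρ. There are at most N/k such arcs.

Apply Lemma 7 with s = B. Every epoch lies inside one window. So the rests of a bundle lie in one box, and a rest within a single epoch lies in a box of the form (a,a). Thus all rests together occupy O(N/B) boxes.

For a stray arc (z,v) with rest (u,v), the slot z lies in the window of u or in the preceding window. So the stray arcs occupy O(N/B) boxes. This gives (R2).

**Strand arcs.** Apply Lemma 7 again, now with s = L. This gives O(N/L) bundles, and every long rest belongs to one of them.

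Trim each bundle by deleting B cells at each end. A bundle with at most 2B cells is deleted entirely. This loses O(BN/L) = O(N/K) rests. Call the remaining long rests *retained*.

A *slice* is a nonempty intersection of a window with an L-epoch. There are O(N/B) slices. Within a slice, the cells left by any one index are at distance at most B from each other. The cells of two different trimmed bundles with the same first epoch are more than B apart. Similar statements hold for the cells entered and for second epochs. Since there are only h indices, we obtain:

> (†) For each slice, at most h bundles have a retained rest beginning in it, and at most h bundles have a retained rest ending in it.

Split the retained rests of each bundle into *groups* according to their boxes. Regard a rest (u,v) as having source u and target v.

The rests of a bundle form a monotone sequence, and its groups are consecutive stretches of that sequence. So the groups of one bundle have disjoint source spans and disjoint target spans. The sources of a group lie in a single slice, and so do its targets. By (†), the family of all groups has overlap at most h.

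By monotonicity, the number of groups in a bundle is at most the number of slices in which its retained rests begin, plus the number in which they end. By (†), there are O(N/B) groups in all.

Now pass from rests to arcs. In a group whose smallest source is u₀, replace each rest (u,v) by its arc (z,v). Discard the arcs with delay greater than ρ. Then discard the arcs with z < u₀. The latter have distinct sources in [u₀−ρ, u₀). So there are at most ρ of them per group, and O(ρN/B) = O(N/K) in all.

The source and target spans of what remains are contained in those of the original group. Hence the overlap is still at most h.

Suppose two remaining arcs of a group satisfy z′ > z+ρ. Then their rests satisfy u′ > z′ > z+ρ ≥ u. Since the group of rests is monotone, the remaining arcs form a ρ-strand. This gives (R1).

**Wild arcs.** Declare all other arcs wild. Each of them has delay greater than ρ, or was lost in the trimming, or was discarded because z < u₀. By (3) and the counts above, there are O(N/K) of them. This gives (R3).

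*Proof of Proposition 6.* We have shown that the diagram is ρ-regular, with c depending only on h, for one of k possible values of ρ. Apply Theorem 4, using N = N₀ + 5n = O(nk³) and lg B ≤ lg R + O(k²). ∎

### 4.4 Proof of Theorem 1

Let s = ⌈L₀ lg² n⌉. Modify the algorithm so that it carries out every reset over a distance less than s by steps. Since resets are sparse, the expected number of added steps is at most

$$\sum_{i=1}^{s}\frac{c_0n}{i}=O(n\lg R+nk^2).$$

The expected number of remaining resets is at most c₀n/s. By Markov's inequality, their number exceeds n/L₀ with probability at most c₀/lg² n.

Let N₀ = ⌊n log_h n − C(n lg R + nγ(n))⌋ for a large constant C. We may assume N₀ ≥ 0. By Proposition 6, at most a 2^{−n} fraction of all inputs can be sorted with at most N₀ steps and at most n/L₀ resets.

So the modified algorithm makes more than N₀ steps with probability 1 − O(1/lg² n). Its expected number of steps is therefore at least N₀ − O(n). Subtracting the added steps proves the theorem. ∎

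## 5. An optimal Quicksort: proof of Theorem 2

The algorithm gives each class of items its own index, as in the American flag sort of McIlroy, Bostic and McIlroy [8]. We cannot afford that method's counting pass. Instead we take the pivots from a growing sample, as in [7], so that the class boundaries are nearly known in advance.

### 5.1 The algorithm

Subarrays of size at most a large constant are sorted directly, at constant cost. For a larger subarray, number its cells 1,…,m and put

$$t=\lfloor m^{1/3}\rfloor,\qquad g=\lfloor m/t\rfloor,\qquad\delta=m^{8/9}.$$

The *margin* consists of the cells j with |j − im/h| ≤ δ for some 1 ≤ i < h. The other cells form h intervals, called *cores* and numbered from left to right. An *attempt* to partition the subarray has three stages.

**Stage 1: sample.** Divide the first tg cells into t blocks of length g. Choose one cell from each block, uniformly and independently. Swap the chosen items into the first t cells, with one index stepping through those cells and another visiting the chosen cells from left to right by resets. Bubble-sort the sample using O(t²) steps.

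For 1 ≤ i < h, copy the sample item of rank ⌊it/h⌋ to a register as the pivot p_i. *Class i* consists of the items in (p_{i−1}, p_i], where p₀ = −∞ and p_h = ∞. Call the pivots *good* if, for every 1 ≤ i < h, the rank of p_i in the subarray is within δ of im/h.

**Stage 2: fill the cores.** Put index i at the left end of core i. The core is *full* once this index has passed its last cell. The index of the first core to become full turns into the *spare index*. From then on it runs through the margin from left to right, using at most h resets.

While some core is not full, take the item under the index of the leftmost such core and find its class i by binary search among the pivots.

- If core i is not full, swap the item with the one under index i, and advance index i.
- If core i is full, swap the item with the one under the spare index, and advance the spare index. If the spare index has no margin cell left, abandon the attempt.

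**Stage 3: finish the margin.** Treat the margin as one array, and order its items by class with h−1 ordinary two-index partitioning passes. Count the margin items of each class. This takes O(δ) steps and comparisons, and O(1) resets. The class sizes are now known. If the pivots are not good, abandon the attempt.

Repeat attempts until one succeeds, and then recurse on the h classes.

### 5.2 Correctness

Suppose the pivots are good. Then core i lies inside the range that class i occupies in sorted order. In particular, the size n_i of class i is at least the size c_i of core i.

An item of class i is sent to the margin only after c_i others have filled core i. Items that have been placed are not touched again in Stage 2. So at most Σ(n_i − c_i) items are sent to the margin. This sum is the size of the margin, so the attempt is not abandoned.

After Stage 2, each core holds items of the correct class. The margin therefore holds the same number of items of each class as it does in sorted order. Hence Stage 3 completes the partition.

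### 5.3 The cost of one call

Let X_y be the number of sampled items among the y smallest items of the subarray. Whatever the arrangement of the subarray, X_y is a sum of t independent indicator variables. Fewer than t cells lie outside the blocks, so

E X_y = yt/m + O(1) and Var X_y ≤ t.

If the pivots are not good, then for some y = ⌊im/h ± δ⌋ the variable X_y deviates from its mean by at least δt/m − O(1) = Ω(m^{2/9}). By Chebyshev's inequality, this has probability O(m^{−1/9}). So the expected number of attempts is 1 + O(m^{−1/9}).

Each iteration of Stage 2 settles a new cell, using at most one step and at most ⌈lg h⌉ comparisons. In expectation, a call therefore makes at most m + O(m^{8/9}) steps and at most ⌈lg h⌉m + O(m^{8/9}) comparisons.

### 5.4 The total cost

The children of a call of size m always have size (m/h)(1 + O(m^{−1/9})). Sizes decrease geometrically along each branch of the recursion, so the product of the error factors stays between two positive constants. Hence every call at depth ℓ has size Θ(m_ℓ), where m_ℓ = n/h^ℓ. The depth of the recursion is at most log_h n + O(1).

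The sizes of the calls at any one depth sum to at most n. The error terms sum to

Σ_ℓ h^ℓ · O(m_ℓ^{8/9}) = O(n).

This proves the bounds on steps and comparisons.

It remains to check that resets are sparse. An attempt makes O(1) resets over a distance O(m), including those that bring the indices into the subarray. It also makes at most t sampling resets over a distance O(m^{2/3}). So the expected number of resets over a distance of at least s is

$$\sum_{\ell:\ m_\ell=\Omega(s)}O(n/m_\ell)\;+\sum_{\ell:\ m_\ell^{2/3}=\Omega(s)}O\big(n/m_\ell^{2/3}\big)=O(n/s),$$

because both sums are geometric. ∎

## 6. What remains open

Theorems 1–3 determine leading terms only. The error γ(n) comes from balancing the length of the chains against the number of scales, and I do not claim it is sharp. In particular, it remains open whether lg n − St(n) is bounded.

The lower bound of Theorem 1 also holds when resets are charged their full distance. The algorithm of Theorem 2 uses the convention of [9] that they are free, so the optimal constant with charged resets is not determined here.
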